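\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}

\title{Strong solidity for the von Neumann algebras of cocompact lattices in $\SL(3)$}
\author{Claude}
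\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\Gamma$ be a cocompact lattice in $\SL(3,K)$, where $K$ is a local field of characteristic zero. Elements of an ultrapower of $\Gamma$ define norms and seminorms on a three-dimensional space over a valued field. Their geometry yields a bound for the left-right representation of $\Gamma\times\Gamma$ far from the identity, which is uniform enough to absorb matrices of polynomial size. Rapid decay provides almost invariant subspaces of this size for the normalizer of any diffuse amenable subalgebra of $L\Gamma$. Hence $L\Gamma$ is strongly solid if and only if $\Gamma$ does not contain $\zz\times\mathbb{F}_2$. In particular, the lattices in $\SL(3,\rr)$ coming from division algebras over $\mathbb{Q}$ give strongly solid $\mathrm{II}_1$ factors, although they are neither bi-exact nor weakly amenable.
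\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{OP} Ozawa and Popa discovered that the free group factors are \textit{strongly solid}: the normalizer of every diffuse amenable subalgebra generates an amenable von Neumann algebra. For a non-amenable factor this property implies solidity (\cite{Oz1}), primeness and absence of Cartan subalgebras. It was later established for all groups which are both weakly amenable and bi-exact (\cite{CS,PV}), and so for lattices in simple Lie groups of rank one. Both hypotheses fail in higher rank, where the structure of the group factors is a long-standing problem (see the Introduction of \cite{BIP}). Boutonnet, Ioana and Peterson proved that these factors have no \textit{weakly compact} Cartan subalgebra (\cite{BIP}), and their bifinite correspondences are described in \cite{OA}. Some of them, such as $L(\SL(3,\zz))\supset L(\zz^2\rtimes\SL(2,\zz))$, are clearly not strongly solid. To our knowledge it has remained open whether any of them is. In this work we settle the question for all cocompact lattices in $\SL(3,K)$, where $K$ is $\rr$, $\cc$ or a $p$-adic field: the only obstruction to strong solidity is a subgroup isomorphic to $\zz\times\mathbb{F}_2$ (Theorem \ref{result}).

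It is useful to recall the argument for a lattice $\Gamma$ in $\SL(2,\rr)$, in the form given in \cite{BC}. If $A\subset L\Gamma$ is diffuse and amenable, weak amenability produces a state on $\mathbb{B}(l^2(\Gamma))$ which lives at infinity and is invariant under the normalizer of $A$ (\cite{OP,Oz2}). A large element $x\in\Gamma$ has an attracting point in $\rr P^1$, which is hardly affected by right translations. The state can therefore be transferred to the nuclear algebra $C(\rr P^1)\rtimes\Gamma$, and the normalizer is amenable. For $\SL(3)$ the first step breaks down, since the lattices do not even have the approximation property (\cite{LS}). The second one works only for those $x$ whose three singular values are far apart (\cite{BIP}, Section 6). Otherwise $x$ only determines a point or a line in the projective plane, and these have non-amenable stabilizers in $\SL(3)$. We replace the first step by an argument based on rapid decay, which gives almost invariant subspaces of $L^2(A)$ whose dimension is polynomial in their distance from the identity. We replace the second one by a counting inequality which holds in every direction.

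Several tools are borrowed. The division of the elements at infinity according to the ranks of the limits of $x/\|x\|$ and $x^{-1}/\|x^{-1}\|$, with inversion exchanging the two singular cases, is the one used by Bassi and R\u{a}dulescu for $\SL(3,\zz)$ (\cite{BR}, Section 3). We take these limits in Robinson's valued field, as in the study of asymptotic cones (\cite{KT}). The counting is done with Hrushovski's coarse dimension (\cite{Hr,BB}). Lemma \ref{doubling} is an analogue of Ruzsa's triangle inequality, and its use on an almost extremal configuration is in the spirit of \cite{GGMT}. Absorbing matrices of subexponential size by taking powers is a familiar device in operator space theory (cf. \cite{Pi}).

Section \ref{s1} collects the facts we need about lattices, coarse dimension and subalgebras of $L\Gamma$. In Section \ref{s2} we attach norms, lines and flags to the elements of an ultrapower of $\Gamma$. The counting inequality is proved in Section \ref{s3}: regular elements are treated in subsection \ref{secreg}, the main singular case in subsection \ref{secbal} and the general case in subsection \ref{secgen}; subsection \ref{seccoef} turns it into a bound for matrix coefficients. The theorem is deduced in Section \ref{s4}.

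\section{Preliminaries}
\label{s1}

\subsection{Cocompact lattices and rapid decay}

Throughout, $K$ is a local field of characteristic zero and $\Gamma$ is a cocompact lattice in $G=\SL(3,K)$. We write $\|\cdot\|$ for the absolute value of $K$, the standard norm of $K^3$ and the associated operator norm. We fix a word length $\ell$ on $\Gamma$ and denote by $B_n$ the ball of radius $n$. By cocompactness $\ell(g)$ and $\log\|g\|$ are comparable up to additive and multiplicative constants.

The group $\Gamma$ has the rapid decay property (\cite{RRS,La}), which passes to finite extensions and direct products (\cite{Jo}). Hence there is a polynomial $D$ such that
\begin{equation}
\label{rd}
\|\lambda(f)\|\leq D(n)\|f\|_2
\end{equation}
for every function $f$ supported on $B_n\subset\Gamma$ or on $B_n\times B_n\subset\Gamma\times\Gamma$, where $\lambda$ is the regular representation. As observed in \cite{Jo}, an amenable subgroup $\Lambda\subset\Gamma$ then satisfies $\#(\Lambda\cap B_n)\leq D(n)^2$.

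\begin{lem}
\label{reducible}
Suppose that $\Gamma$ does not contain $\zz\times\mathbb{F}_2$. Then every subgroup of $\Gamma$ which does not span $M_3(K)$ is amenable.
\end{lem}
\begin{proof}
Otherwise, by the Tits alternative, there is a free subgroup $\Lambda$ of rank $2$ which does not span $M_3(K)$. If $\Lambda$ were irreducible on $K^3$, its commutant would be a cubic field and $\Lambda$ would be abelian. So $\Lambda$ preserves a line or a plane, and there is an unbounded sequence $s_n\in G$ such that $s_n^{-1}as_n$ is bounded for every $a\in\Lambda$. By cocompactness we can take $s_n\in\Gamma$. Infinitely many of the $s_n$ conjugate the two generators of $\Lambda$ to the same pair, hence the centralizer of $\Lambda$ in $\Gamma$ is infinite. Since $\Gamma$ is virtually torsion-free, this centralizer contains a copy of $\zz$, which meets $\Lambda$ trivially.
\end{proof}

\begin{lem}
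\label{gap}
Suppose that $\Gamma$ does not contain $\zz\times\mathbb{F}_2$. There is $T>0$ such that, for every $n\geq1$ and every unit vector $v\in K^3$, the set
\[
S(n,v)=\{g\in B_n \;|\; \dist(gv,Kv)\leq e^{-Tn}\}
\]
has at most $D(n)^2$ elements.
\end{lem}
\begin{proof}
By Lemma \ref{reducible} it is enough to show that the group generated by $S(n,v)$ does not span $M_3(K)$. If it does, there is a basis $g_1,\dots,g_9$ of $M_3(K)$ made of products of at most eight elements of $S(n,v)$. Let $\Delta\neq0$ be its determinant with respect to the matrix units. Below, $c$ denotes constants depending only on $\Gamma$ and $\ell$. The $g_i$ have norm at most $c^n$ and lie within $c^ne^{-Tn}$ of the proper subspace $\{m \;|\; mv\in Kv\}$. Thus $\|\Delta\|\leq c^ne^{-Tn}$.

By Margulis' arithmeticity theorem (\cite{Ma}, Chapter IX), $\Gamma$ is conjugate over $\overline K$ to a group of matrices with entries in a number field. Conjugation does not change $\Delta$. Since $g_i\in B_{8n}$, the logarithmic height of $\Delta$ is $O(n)$, and the product formula gives $\|\Delta\|\geq c^{-n}$. This is impossible for $T$ large.
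\end{proof}

\subsection{Coarse dimension}
\label{secdim}

Fix a free ultrafilter on $\nn$ and integers $k_i\rightarrow\infty$. We consider an ultraproduct of structures with sorts $\Gamma$, $K$, $\rr$, and denote its sorts by ${}^*\Gamma$, ${}^*K$, ${}^*\rr$. The language is countable. It contains the algebraic operations, matrix entries, norms, word length, the order and the exponential of $\rr$, the constant $k=(k_i)$, and possibly further symbols. We also require that, for every formula $\varphi(a,b)$ with $a$ ranging over a power of $\Gamma$, it contains the counting function $b\mapsto\#\{a \;|\; \varphi(a,b)\}$.

Sets of parameters are always countable, and $a\equiv_Ca'$ means that $a$ and $a'$ satisfy the same formulas with parameters in $C$. The ultraproduct is $\aleph_1$-saturated. In particular, if $a\equiv_Ca'$, for every $b$ there is $b'$ with $(a,b)\equiv_C(a',b')$.

\begin{defn}
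An element $g\in{}^*\Gamma$ is \textit{short} if $\ell(g)\leq Lk$ for some $L\in\nn$, and \textit{long} otherwise. The \textit{coarse dimension} of a finite tuple $a$ of short elements over $C$ is
\[
\delta(a/C)=\inf\{\st(k^{-1}\log\#X) \;|\; X \mbox{ is definable over } C,\ a\in X\},
\]
where $\st$ is the standard part.
\end{defn}

The parameters may be long. The following properties are standard (\cite{Hr}, Section 2; \cite{BB}, Section 2.1).
\begin{itemize}
\item[(D1)] The number $\delta(a/C)$ is finite, depends only on the type of $(a,C)$, and is the infimum of $\delta(a/C_0)$ over the finite sets $C_0\subset C$.
\item[(D2)] $\delta(a,b/C)=\delta(a/C,b)+\delta(b/C)$.
\item[(D3)] If $C\subset C'$, there is $a'\equiv_Ca$ with $\delta(a'/C')=\delta(a/C)$.
\end{itemize}
Since $\Gamma$ grows at most exponentially, $\delta(g/C)$ is at most a constant times $\st(\ell(g)/k)$. By (D2), adding $b$ to the parameters lowers any dimension by at most $\delta(b/C)$, and tuples which are definable from each other over $C$ have the same dimension.

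Two countable sets $W_1$, $W_2$ of short elements are \textit{independent over $C$} if $\delta(b_1,b_2/C)=\delta(b_1/C)+\delta(b_2/C)$ for all finite tuples $b_i$ from $W_i$. Given such a set $W$ and any finite tuple $x$, there is $(x_2,W_2)\equiv_C(x,W)$ with $W$ and $W_2$ independent over $C$: apply (D3) to the elements of $W$ one after the other, and then use saturation.

\begin{lem}
\label{shannon}
Let $a$ be a short tuple.
\begin{itemize}
\item[(i)] If $W_1$, $W_2$ are independent over $C$, then $\delta(a/C)\leq\delta(a/C,W_1)+\delta(a/C,W_2)$.
\item[(ii)] If they are independent over $C\cup\{a\}$, then
\[
\delta(a/C,W_1)+\delta(a/C,W_2)\leq\delta(a/C)+\delta(a/C,W_1,W_2).
\]
\end{itemize}
\end{lem}
\begin{proof}
By (D1) we can replace $W_i$ with a finite tuple $b_i$. Omitting $C$, we have $\delta(a,b_1,b_2)+\delta(a)\leq\delta(a,b_1)+\delta(a,b_2)$ by (D2). In case (i) we combine this with $\delta(a,b_1,b_2)\geq\delta(b_1)+\delta(b_2)$. In case (ii) it is an equality, and we combine it with $\delta(b_1,b_2)\leq\delta(b_1)+\delta(b_2)$.
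\end{proof}

\begin{lem}
\label{rddim}
Let $g$, $p$ be short elements of ${}^*\Gamma$, or of ${}^*\Gamma\times{}^*\Gamma$. Then $2\delta(g,p/C)\leq\delta(g/C)+\delta(p/C)+\delta(gp/C)$. Equivalently,
\[
\delta(g/C,p)+\delta(g/C,gp)\leq\delta(g/C).
\]
\end{lem}
\begin{proof}
Let $X_1\ni g$, $X_2\ni p$, $X_3\ni gp$ be $C$-definable subsets of a ball of radius $Lk$. By (\ref{rd}), the number of pairs in $X_1\times X_2$ with product in $X_3$ is at most $D(Lk)(\#X_1\,\#X_2\,\#X_3)^{1/2}$.
\end{proof}

\subsection{Normalizers of amenable subalgebras}
\label{secamen}

Let $M=L\Gamma\subset l^2(\Gamma)$, with its trace $\tau$, and let $P_n$ be the projection onto $l^2(B_n)$. Let $A\subset M$ be a diffuse amenable von Neumann subalgebra, whose unit $1_A$ may differ from $1$, and put $\tau_A=\tau/\tau(1_A)$. The projection $e_A$ onto $L^2(A)$ restricts to a completely positive contraction $E_A:M\rightarrow A$. Let $\GG$ be a group of unitaries of $1_AM1_A$ normalizing $A$. We write $U_u$ for the conjugation by $u\in\GG$ on $L^2(A)$, and $L_a$, $R_a$ for the left and right multiplications by $a\in A$.

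All random variables take finitely many values. An $M$-valued random variable is \textit{symmetric} if its law is invariant under the adjoint operation.

\begin{lem}
\label{growth}
We have $\|e_AP_ne_A\|_{\HS}\leq D(n)$ for every $n$.
\end{lem}
\begin{proof}
Since $A$ is amenable, $a\otimes\bar b\mapsto\tau(E_A(a)E_A(b)^*)$ is contractive on $M\otimes_{\min}\overline M$ (\cite{Co}). Its value at $\lambda(g)\otimes\overline{\lambda(h)}$ is the matrix entry of $e_A$ associated to $g$ and $h$. By (\ref{rd}) and duality $\|P_ne_AP_n\|_{\HS}\leq D(n)$, and this operator has the same non-zero eigenvalues as $e_AP_ne_A$.
\end{proof}

\begin{lem}
\label{lower}
Let $v$, $v'$ be random contractions in $1_AM1_A$ which are independent and identically distributed conditionally on a third random variable. Suppose that $v$ is symmetric and that $vAv'^*\subset A$. Let $Z$ be the operator $\xi\mapsto v\xi v'^*$ on $L^2(A)$. Then the map $\Phi(T)=\E\,ZTZ^*$ on the Hilbert--Schmidt operators of $L^2(A)$ satisfies
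\[
\|\Phi\|\geq(\E\,\tau_A(v^*v))^4.
\]
\end{lem}
\begin{proof}
For every value of $v$ choose a contraction $y(v)\in\cc[\Gamma]$, in such a way that $y(v^*)=y(v)^*$. Let $B_R$ contain their supports. For $j$ even take independent copies $(v_i,v_i')$, $i\leq j$, and put $V=v_j\cdots v_1$, $Y=y(v_j)\cdots y(v_1)$; define $V'$, $Y'$ similarly. Consider
\[
m_j=\E\,\langle YY'^*,VV'^*\rangle=\E\,\tau((V^*Y)(V'^*Y')^*).
\]
The operator $\sigma=\E\,\langle\,\cdot\,,VV'^*\rangle VV'^*$ is the image under $\Phi^j$ of $\langle\,\cdot\,,1_A\rangle1_A$. The vector $YY'^*$ has norm at most $1$ and is supported on $B_{2Rj}$. Hence, by Lemma \ref{growth},
\[
|m_j|^2\leq\E\,\|P_{2Rj}(VV'^*)\|_2^2=\Tr(\sigma\,e_AP_{2Rj}e_A)\leq\|\Phi\|^jD(2Rj).
\]
On the other hand $V^*Y$ and $V'^*Y'$ are conditionally independent and identically distributed. Thus $m_j$ is the mean of the squared $2$-norm of their conditional mean, and $m_j\geq|\E\,\tau(V^*Y)|^2$. The operator $\Psi(\xi)=\E\,v^*\xi\,y(v)$ on $l^2(\Gamma)$ is self-adjoint by symmetry. So, by Jensen's inequality,
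\[
\E\,\tau(V^*Y)=\langle\Psi^j1_A,1_A\rangle\geq\tau(1_A)\,(\E\,\tau_A(v^*y(v)))^j.
\]
Letting $j\rightarrow\infty$ we obtain $\|\Phi\|\geq(\E\,\tau_A(v^*y(v)))^4$. By Kaplansky's theorem $y(v)$ can be taken arbitrarily close to $v$ in $2$-norm.
\end{proof}

The next statement plays the role of weak compactness (\cite{OP}).

\begin{prop}
\label{folner}
For every $\epsilon>0$ there is $\epsilon_0>0$ with the following property. Let $u$ be a symmetric random element of $\GG$, let $c\in A$ satisfy $0\leq c\leq1_A$ and $\tau_A(c)\leq\epsilon_0$, and let $n\in\nn$. There is a non-zero projection $q\leq e_A$ of finite rank such that
\[
\E\,\|U_uqU_u^*-q\|_{\HS}^2+\Tr(q(L_c+R_c))+\Tr(qP_n)\leq\epsilon\Tr(q).
\]
\end{prop}
\begin{proof}
Put $Q=e_AP_ne_A$. Let $a=a_0^m$, where $a_0$ is a Haar unitary of $A$ and $m$ is uniform on $\{-N,\dots,N\}$. The powers of $a_0$ tend weakly to zero and $Q$ has finite rank, so for $N$ large $\|\E\,L_a^*QL_a\|_{\HS}\leq\epsilon_0$.

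Define $(v,v')$ as follows. With probability $1/2$ it is $(u,u)$. Otherwise $v$ and $v'$ are independent, and each of them is $1_A$, $1_A-c$ or a sample of $a$ with equal probabilities. Then $\E\,\tau_A(v^*v)\geq1-\epsilon_0/3$, and Lemma \ref{lower} gives $\|\Phi\|>1-2\epsilon_0$. The map $\Phi$ is self-adjoint and preserves positivity. Hence there is $T\geq0$ with $\|T\|_{\HS}=1$ and $\E\,\langle ZTZ^*,T\rangle\geq1-2\epsilon_0$. Every term of this mean is at most $1$. Looking at the pairs $(u,u)$, $(a,1_A)$, $(1_A-c,1_A)$ and $(1_A,1_A-c)$, we find
\[
\E\,\|U_uTU_u^*-T\|_{\HS}^2\leq8\epsilon_0,\qquad \E\,\|L_aTL_a^*-T\|_{\HS}^2\leq72\epsilon_0,
\]
and $\Tr(T^2(L_c+R_c))\leq72\epsilon_0$. The second inequality and the choice of $a$ give $\Tr(T^2Q)\leq\epsilon_0+2\sqrt{72\epsilon_0}$.

Let $q_t=\chi_{(t,\infty)}(T^2)$. Then $\int_0^\infty q_t\,dt=T^2$ and, by Connes' inequality (\cite{Co}, Section 1.2),
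\[
\int_0^\infty\|U_uq_tU_u^*-q_t\|_{\HS}^2\,dt\leq2\|U_uTU_u^*-T\|_{\HS}.
\]
So the left hand side in the statement, evaluated at $q_t$, has integral $O(\sqrt{\epsilon_0})$, while $\int_0^\infty\Tr(q_t)\,dt=1$. For $\epsilon_0$ small some $q_t$ is as required.
\end{proof}

\subsection{Non-amenable subalgebras}

We need a variant of the usual criterion for non-amenability, in which the witnesses belong to the group ring and are close to a prescribed group of unitaries.

\begin{lem}
\label{witness}
Suppose that the von Neumann algebra $P\subset1_AM1_A$ generated by $\GG$ has no amenable direct summand, and let $\rho,\epsilon>0$. There are a symmetric random element $u\in\GG$ and contractions $y(u)\in\cc[\Gamma]$, with $y(u^*)=y(u)^*$, such that
\[
\|y(u)-u\|_2\leq\epsilon,\qquad\|\E\,y(u)\otimes\overline{y(u)}\|_{\min}\leq\rho.
\]
\end{lem}
\begin{proof}
Let $H=L^2(P)$ and let $\mathcal S$ be the compact convex set of $\GG$-central states on $\mathbb B(H)$. Let $e\in P^{**}\subset\mathbb B(H)^{**}$ be the central projection of $P^{**}$ supporting the normal functionals. For $\varphi\in\mathcal S$ the functional $\varphi(e\cdot e)$ is $\GG$-central and normal on $P$, hence $P$-central. It must vanish, since otherwise $P$ would have an amenable summand (\cite{Co}). Thus $\varphi|_P$ is singular, and so it vanishes on projections of trace arbitrarily close to $\tau(1_A)$. By the minimax theorem there is $b\in P$ with $0\leq b\leq1_A$, $\|1_A-b\|_2\leq\epsilon/4$ and $\varphi(b)<\rho^2/4$ for every $\varphi\in\mathcal S$.

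We claim that $\|\E\,bub\otimes\overline{bub}\|_{\min}\leq\rho/2$ for some symmetric $u$. Suppose not. For a finite symmetric set $S\subset\GG$ consider the positive contraction $\Phi(T)=\frac12T+\frac1{2\#S}\sum_{s\in S}sTs^*$ on the Hilbert--Schmidt operators of $H$. Its powers are averages over symmetric random elements of $\GG$. So for every $m$ there is a unit vector $T$ such that $T_m=\Phi^m(bTb)$ satisfies $\|bT_m\|_{\HS}>\rho/2$. Moreover $\|T_m\|_{\HS}\leq1$ and $\langle(1-\Phi)T_m,T_m\rangle\leq1/(2m)$. Letting first $m$ and then $S$ grow, the states $\Tr(T_m^*\cdot T_m)/\|T_m\|_{\HS}^2$ accumulate at some $\varphi\in\mathcal S$ with $\varphi(b)\geq\varphi(b^2)\geq\rho^2/4$. This contradiction proves the claim.

The linear group $\Gamma$ is exact (\cite{GHW}), hence $C^*_{red}(\Gamma)$ is locally reflexive (\cite{BO}, Chapter 9). As $M$ is a direct summand of $C^*_{red}(\Gamma)^{**}$, there are completely positive contractions $\theta$ from the span of $1$ and the values of $bub$ to $C^*_{red}(\Gamma)$ which converge to the inclusion point-ultraweakly. Passing to convex combinations, they converge pointwise in $2$-norm. They do not increase the minimal tensor norm, and $\|bub-u\|_2\leq\epsilon/2$. It remains to approximate $\theta(bub)$ in norm by contractions $y(u)\in\cc[\Gamma]$, compatibly with the adjoint.
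\end{proof}

\section{A boundary at exponential scale}
\label{s2}

In this section and in the next one we assume that $\Gamma$ does not contain $\zz\times\mathbb F_2$, and we work in the ultraproduct of subsection \ref{secdim}.

For $\alpha\in{}^*K$ put $|\alpha|=\st(\|\alpha\|^{1/k})$. The ring $\mathcal O=\{|\alpha|<\infty\}$ modulo the ideal $\{|\alpha|=0\}$ is a field $\KK$, on which $|\cdot|$ is an ultrametric absolute value taking all positive real values. Let $V=\KK^3$ with the norm $|v|=\max_i|v_i|$. Short elements act on $V$ through $\SL(3,\KK)$, and bounded elements of ${}^*G$ act by isometries.

A norm $N$ on $V$ is \textit{split} if it has an orthonormal basis, that is, a basis in which $N(v)=\max_i|v_i|$. By Gaussian elimination, an orthonormal family in a subspace can then be completed to an orthonormal basis of that subspace. For a subspace $\xi$ we denote by $N/\xi$ the seminorm $v\mapsto\inf_{u\in\xi}N(v+u)$. For $p$ short we put $N_p(v)=|p^{-1}v|$, so that $N_{gp}=N_p\circ g^{-1}$. The symbol $\propto$ denotes equality up to a positive real factor.

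\begin{defn}
A seminorm on $V$ is \textit{$C$-invariant} if its value at the class of $v\in\mathcal O^3$ depends only on the type of $v$ over $C$. A subspace is $C$-invariant if the same is true for its characteristic function.
\end{defn}

Invariance is preserved by positive multiples, maxima, pointwise limits and kernels and, in virtue of saturation, by sums of subspaces and by the operation $N/\xi$.

\begin{lem}
\label{norms}
Every split norm is proportional to $N_p$ for some short $p$. If $N_p$ is $C$-invariant, then $\delta(p/C)=0$.
\end{lem}
\begin{proof}
After rescaling, a split norm has an orthonormal basis of determinant $1$. We lift it to an element of ${}^*G$, which by cocompactness is the product of an element $p\in{}^*\Gamma$ and a bounded element. This $p$ is short and has the required property.

Suppose that $N_p$ is $C$-invariant, and take $p'\equiv_Cp$ with $\delta(p'/C,p)=\delta(p/C)$. Given $v'$, choose $v$ with $(p,v)\equiv_C(p',v')$; then $N_{p'}(v')=N_p(v)=N_p(v')$. So $p^{-1}p'$ is an isometry of $V$ and $\st(\ell(p^{-1}p')/k)=0$. This gives $\delta(p'/C,p)=0$.
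\end{proof}

Let now $x$ be long, with Cartan decomposition $x=\kappa\diag(\sigma_1,\sigma_2,\sigma_3)\kappa'$, where $\|\sigma_1\|\geq\|\sigma_2\|\geq\|\sigma_3\|$. The formula $q_x(v)=\st((\|x^{-1}v\|/\|x^{-1}\|)^{1/k})$ defines an $x$-invariant seminorm on $V$. Since $|\sigma_3/\sigma_1|=0$, in the orthonormal basis given by the columns of $\kappa$ we have
\[
q_x(v)=\max(r(x)|v_2|,|v_3|),\qquad r(x)=|\sigma_3/\sigma_2|\in[0,1].
\]
If $g$ and $h$ are short, then $q_{gx}\propto q_x\circ g^{-1}$, while $q_{xh}$ lies between two positive multiples of $q_x$.

\begin{defn}[cf. \cite{BR}, Section 3]
A long element $x$ is \textit{singular} if $r(x)>0$, and \textit{balanced} if $r(x)=1$. It is \textit{regular} if neither $x$ nor $x^{-1}$ is singular.
\end{defn}

Being singular and being regular are preserved under multiplication by short elements on both sides. If $x$ is regular, $\sigma_1^{-1}x$ reduces to a matrix of rank one whose range lies in the plane $\ker q_x$. This gives an $x$-invariant flag $\ff(x)$, with $\ff(gxh)=g\ff(x)$.

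If $x$ is singular, $\xi(x)=\ker q_x$ is a line and $\xi(gxh)=g\xi(x)$. For $t\geq0$ we define the split norm
\[
N_{x,t}=\max(e^{-t}|\cdot|,q_x)
\]
and choose a short element $w_t(x)$ with $N_{w_t(x)}\propto N_{x,t}$. Put $W(x)=\{w_t(x) \;|\; t\in\nn\}$. Then
\begin{equation}
\label{ray}
\delta(w_t(x)/x)=0\ \mbox{ for all } t,\qquad q_x=\lim_tN_{x,t}\ \mbox{ is $W(x)$-invariant}.
\end{equation}
We have $N_{x,t}/\xi(x)=q_x$ as soon as $e^{-t}\leq r(x)$, and $x$ is balanced exactly when $q_x\propto|\cdot|/\xi(x)$. It follows that $w_t(x)^{-1}x$ is balanced for $e^{-t}=r(x)$.

\begin{lem}
\label{flag}
Let $g$ be short and let $\ff$ be a $C_1$-invariant flag such that $g\ff$ is $C_2$-invariant. There is a short $p$ with $\delta(p/C_1)=\delta(gp/C_2)=0$.
\end{lem}
\begin{proof}
For $\ff=(\ff_1\subset\ff_2)$ and $0<r_1\leq r_2\leq r_3$ let
\[
N_{\ff,r}=\max(r_1|\cdot|,\ r_2|\cdot|/\ff_1,\ r_3|\cdot|/\ff_2).
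\]
This norm is $C_1$-invariant, and equals $\max_ir_i|v_i|$ in any orthonormal basis adapted to $\ff$. In orthonormal bases adapted to $\ff$ and $g\ff$ the matrix $(g_{ij})$ of $g$ is upper triangular. Put $r_i'=r_i/|g_{ii}|$. If $r_2/r_1$ and $r_3/r_2$ are large, then $r'$ is increasing and $r_i'|g_{ij}|\leq r_j$ for $i<j$. In this case $N_{g\ff,r'}=N_{\ff,r}\circ g^{-1}$, and we apply Lemma \ref{norms} with $N_p\propto N_{\ff,r}$.
\end{proof}

\begin{lem}
\label{oneside}
If $x$ is singular and $h$ is short, then $\delta(h/C,x)+\delta(h/C,xh)\leq\delta(h/C)$.
\end{lem}
\begin{proof}
We first prove the inequality with $hx$ in place of $xh$. Let $q=q_x\circ h^{-1}\propto q_{hx}$, and let $c>0$ be such that $N_h=c|\cdot|$ on the line $\ker q$. On a complement of this line both norms are bounded by a multiple $Lq$. Hence $\max(N_h,Lq)=\max(c|\cdot|,Lq)$. So for $e^t\geq L$ the norm
\[
N_{x,t}\circ h^{-1}=\max(e^{-t}N_h,q)=\max(e^{-t}c|\cdot|,q)
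\]
is $hx$-invariant. Thus $p=w_t(x)$ satisfies $\delta(p/x)=\delta(hp/hx)=0$, and Lemma \ref{rddim} applies.

The map $g\mapsto{}^tg^{-1}$ is another embedding of $\Gamma$ as a cocompact lattice, for which $x^{-1}$ is singular. The statement follows from the first part, applied to this embedding and to $h^{-1}$, $x^{-1}$.
\end{proof}

The assumption on $\Gamma$ enters only through the following lemma.

\begin{lem}
\label{line}
Let $g$ be short. If there is a line $\xi$ such that $\xi$ and $g\xi$ are $C$-invariant, then $\delta(g/C)=0$.
\end{lem}
\begin{proof}
Let $v\in{}^*K^3$ be a unit vector whose class spans $\xi$, and take $g'\equiv_Cg$ with $\delta(g'/C,g,v)=\delta(g/C)$. By invariance $g'\xi=g\xi$. Hence $g^{-1}g'$ belongs to $S(Lk,v)$ for some $L\in\nn$. This set is definable over $v$ and has at most $D(Lk)^2$ elements by Lemma \ref{gap}.
\end{proof}

\section{Transitions and their dimensions}
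\label{s3}

We want to compare the number of pairs $(g,h)$ which can be applied to a given long element with the total number of such pairs. The comparison is expressed by the following quantity.

\begin{defn}
A \textit{transition} $\ft$ consists of a set of parameters $C$, a long element $x$ and a pair $\gamma=(g,h)$ of short elements. Its \textit{ends} are $x$ and $x'=\gamma\cdot x=gxh^{-1}$. We put $b(\ft)=\delta(\gamma/C,x)+\delta(\gamma/C,x')$ and define the \textit{excess}
\[
\ex(\ft)=4b(\ft)-\delta(\gamma/C)-3\delta(g/C)-3\delta(h/C).
\]
A transition is regular, singular or balanced if both its ends are.
\end{defn}

We shall prove that the excess is never positive. It does not change under the \textit{reversal} $(x,\gamma)\mapsto(x',\gamma^{-1})$, nor under the \textit{inversion} $(x,g,h)\mapsto(x^{-1},h,g)$. From now on $C$ is omitted from the notation: it is understood to be part of every set of parameters.

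\subsection{Regular transitions}
\label{secreg}

\begin{prop}
\label{regular}
A regular transition has $\ex(\ft)\leq0$.
\end{prop}
\begin{proof}
We have $\ff(x')=g\ff(x)$ and $\ff(x'^{-1})=h\ff(x^{-1})$. Lemma \ref{flag} gives a short $p\in{}^*\Gamma\times{}^*\Gamma$ with $\delta(p/x)=\delta(\gamma p/x')=0$. By Lemma \ref{rddim}, $b(\ft)\leq\delta(\gamma)\leq\delta(g)+\delta(h)$.
\end{proof}

\subsection{Balanced transitions}
\label{secbal}

In this subsection $\ft$ is a fixed balanced transition. A singular element carries no flag, so we use two independent copies of it. This gives one inequality when the copies share $g$, and another one when they share both $g$ and $h$. The error term is the following.

\begin{defn}
The \textit{overlap} $\ov(\ft)$ is the supremum of $\delta(w)$ over the short tuples $w$ such that $\delta(w/\gamma)=0$ and at least one of $\delta(w/x)$, $\delta(w/x')$ is zero.
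\end{defn}

Put $y=gx=x'h$ and $z=xh^{-1}=g^{-1}x'$. These elements are singular, with
\begin{equation}
\label{yz}
q_y\propto q_x\circ g^{-1},\qquad q_z\propto q_{x'}\circ g.
\end{equation}
Let $W=W(x)\cup W(x')\cup W(y)\cup W(z)$. A \textit{copy over $g$} is a triple $(x_2,h_2,W_2)\equiv_g(x,h,W)$ such that $W$ and $W_2$ are independent over $g$. A \textit{copy over $\gamma$} is defined in the same way, and has $h_2=h$. The original objects carry the index $1$ and their copies the index $2$. We write $\xi_i=\xi(x_i)$, so that $\xi(x_i')=g\xi_i$.

\begin{lem}
\label{equal}
If $\xi_1=\xi_2$ for a copy over $g$ or over $\gamma$, then $\delta(g)\leq2\ov(\ft)$.
\end{lem}
\begin{proof}
Since the ends are balanced, $q_{x_1}=q_{x_2}$ and $q_{x_1'}=q_{x_2'}$. By (\ref{ray}) and Lemma \ref{norms}, every element of $W(x)\cup W(x')$ has dimension zero over $W_2$. By independence it has dimension zero over $\gamma$. So finite tuples from $W(x)$, or from $W(x')$, have dimension at most $\ov(\ft)$. Finally $\delta(g/W(x),W(x'))=0$ by Lemma \ref{line}.
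\end{proof}

\begin{lem}
\label{overg}
If $\xi_1\neq\xi_2$ for a copy over $g$, then $2\delta(g/x)+2\delta(g/x')\leq3\delta(g)$.
\end{lem}
\begin{proof}
The flag $\xi_1\subset\xi_1+\xi_2$ is invariant over $W(x_1)\cup W(x_2)$, and its image under $g$ is invariant over $W(x_1')\cup W(x_2')$. By Lemmas \ref{flag} and \ref{rddim},
\[
\delta(g/W(x_1),W(x_2))+\delta(g/W(x_1'),W(x_2'))\leq\delta(g).
\]
By Lemma \ref{shannon}(ii) and (\ref{ray}), the first term is at least $2\delta(g/x)-\delta(g)$ and the second one is at least $2\delta(g/x')-\delta(g)$.
\end{proof}

For copies over $\gamma$ we need a more precise description of the geometry.

\begin{lem}
\label{geometry}
Suppose that $\xi_1\neq\xi_2$ for a copy over $\gamma$. There are $s,s'\geq0$ and $c>0$ such that the norms $N=N_{x_i,s}$ and $N'=cN_{x_i',s'}\circ g$ do not depend on $i\in\{1,2\}$ and satisfy:
\begin{itemize}
\item[(i)] $N=\max(N/\xi_1,N/\xi_2)$ and $N'=\max(N'/\xi_1,N'/\xi_2)$;
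\item[(ii)] the norm $N''=\max(N,N')$ is split, and for each $i$
\[
N''=\max(N,N'/\xi_i)=\max(N',N/\xi_i).
\]
\end{itemize}
\end{lem}
\begin{proof}
Choose an orthonormal basis $f_1,f_2,f_3$ for $|\cdot|$ such that $f_1$ spans $\xi_1$ and a unit vector $\alpha f_1+\beta f_2$ spans $\xi_2$. Put $e^{-s}=|\beta|$. If $s=0$ both norms $N_{x_i,s}$ equal $|\cdot|$. If $s>0$ then $|\alpha|=1$, and both equal $\max(|\beta v_1|,|v_2|,|v_3|)$. In either case $\beta^{-1}f_1$, $\beta^{-1}(\alpha f_1+\beta f_2)$, $f_3$ is an orthonormal basis for the common norm $N$. We call it $e_1,e_2,e_3$; thus $e_i\in\xi_i$ for $i=1,2$.

Define $s'$ in the same way from the lines $g\xi_i$. Then $e_1$ and $e_2$ are orthogonal for $N'$ as well, and (i) follows. Choose $c$ so that $N'=N$ on $\xi_1$. Since $x_1\equiv_\gamma x_2$, also $N'=N$ on $\xi_2$. Completing $e_1,e_2$ to an orthonormal basis for $N'$, we find $t_1,t_2\in\KK$ and $\nu>0$ such that, in the basis $e_1,e_2,e_3$,
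\[
N'(v)=\max(|v_1+t_1v_3|,\ |v_2+t_2v_3|,\ \nu|v_3|).
\]
The seminorm $N'/\xi_i$ is obtained by deleting the $i$-th term. So the supremum of $(N'/\xi_i)(v)/N(v)$ is $\mu_i=\max(1,\nu,|t_{3-i}|)$. For the given $s$, $s'$, $c$ this supremum depends only on the type of $(x_i,\gamma)$, hence $\mu_1=\mu_2$. It follows that
\[
\max(N,N'/\xi_i)(v)=\max(|v_1|,|v_2|,\mu_1|v_3|)=N''(v)
\]
for both values of $i$. The other equality in (ii) is obtained by exchanging $N$ and $N'$.
\end{proof}

\begin{lem}
\label{overgamma}
If $\xi_1\neq\xi_2$ for a copy over $\gamma$, then
\[
2\delta(g/h,x)+2\delta(g/h,x')\leq\delta(g/h)+8\ov(\ft).
\]
\end{lem}
\begin{proof}
With the notation of Lemma \ref{geometry}, let $w=w_s(x)$, $w'=w_{s'}(x')$, and choose a short $p$ with $N_p\propto N''$. Thus $N\propto N_w$ and $N'\propto N_{g^{-1}w'}$. Since $N$ is both $W_1$-invariant and $W_2$-invariant, Lemma \ref{shannon}(i) gives $\delta(w/\gamma)=0$. In the same way $\delta(w'/\gamma)=0$. Hence
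\[
\delta(w,w')\leq2\ov(\ft).
\]
Put $B=\{h,w,w'\}$. Then $\delta(p/B,g)=0$, and so $W_1$, $W_2$ remain independent over $B\cup\{g,p\}$.

Since the ends are balanced, (\ref{yz}) gives
\[
(N/\xi_i)\circ g^{-1}\propto q_{y_i},\qquad N'/\xi_i\propto q_{z_i}.
\]
By Lemma \ref{geometry}(i) the norm $N_{gw}$ is invariant over $W(y_1)\cup W(y_2)$. By Lemma \ref{geometry}(ii) the norm $N_{gp}$ is the maximum of a multiple of $N_{w'}$ and a multiple of $q_{y_i}$. Therefore
\[
\delta(g/B,W(y_1),W(y_2))=0,\qquad\delta(gp/B,W(y_i))=0\quad(i=1,2).
\]
Applying Lemma \ref{shannon}(ii) over $B\cup\{gp\}$, we obtain
\[
\delta(g/B,gp)\geq\sum_{i=1}^2\delta(g/B,W(y_i))\geq2\delta(g/h,W(y))-2\delta(w,w').
\]
By (\ref{ray}) and $y=x'h$ we have $\delta(g/h,W(y))\geq\delta(g/h,x')$. Thus
\[
\delta(g/B,gp)\geq2\delta(g/h,x')-4\ov(\ft).
\]
Symmetrically, $N_{g^{-1}w'}$ is invariant over $W(z_1)\cup W(z_2)$, and $N_p$ is the maximum of a multiple of $N_w$ and a multiple of $q_{z_i}$. Since $z=xh^{-1}$, the same argument gives
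\[
\delta(g/B,p)\geq2\delta(g/h,x)-4\ov(\ft).
\]
Finally, using $\delta(gp/B,g)=0$,
\[
\delta(g/h)\geq\delta(g/B)=\delta(gp/B)+\delta(g/B,gp)\geq\delta(g/B,p)+\delta(g/B,gp).
\]
The result follows.
\end{proof}

\begin{prop}
\label{balanced}
A balanced transition has $\ex(\ft)\leq10\ov(\ft)$.
\end{prop}
\begin{proof}
We have $\delta(\gamma/x)\leq\delta(g/x)+\delta(h/y)$ and $\delta(\gamma/x')=\delta(h/x')+\delta(g/h,x')$. By Lemma \ref{oneside}, $\delta(h/y)+\delta(h/x')\leq\delta(h)$. Together with the same computation for the reversed transition, this gives
\begin{equation}
\label{twobounds}
\begin{split}
b(\ft)&\leq\delta(g/x)+\delta(g/h,x')+\delta(h),\\
b(\ft)&\leq\delta(g/x')+\delta(g/h,x)+\delta(h).
\end{split}
\end{equation}
Take a copy over $g$ and a copy over $\gamma$. Suppose that $\xi_1=\xi_2$ for one of them. From $b(\ft)\leq2\delta(g)+\delta(h)$ and $\delta(\gamma)\geq\delta(h)$ we get $\ex(\ft)\leq5\delta(g)$, and Lemma \ref{equal} applies. Otherwise we add the inequalities (\ref{twobounds}) and use Lemmas \ref{overg} and \ref{overgamma}:
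\[
4b(\ft)\leq3\delta(g)+\delta(g/h)+8\ov(\ft)+4\delta(h).
\]
Since $\delta(g/h)+\delta(h)=\delta(\gamma)$, this says that $\ex(\ft)\leq8\ov(\ft)$.
\end{proof}

\subsection{From balanced transitions to arbitrary transitions}
\label{secgen}

Composing a transition with a reversed copy of itself will remove both the overlap and the assumption that the ends are balanced.

\begin{lem}
\label{doubling}
Let $\ft=(x,\gamma)$ be a transition and $w$ a short tuple, possibly empty, with $\delta(w/x)=\delta(w/\gamma)=0$. There is a transition $\hat\ft=(x',\hat\gamma)$, both of whose ends have the same type as $x'$, such that
\[
\ex(\hat\ft)\geq2\ex(\ft),\qquad\delta(\hat\gamma)\leq2\delta(\gamma)-\delta(w).
\]
\end{lem}
\begin{proof}
By (D3) there is $\gamma_2\equiv_{x,w}\gamma$ independent of $\gamma$ over $\{x,w\}$, hence over $x$. Let $\hat\gamma=\gamma_2\gamma^{-1}=(\hat g,\hat h)$, so that the ends of $\hat\ft$ are $x'$ and $x_2'=\gamma_2\cdot x$. We have
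\[
\delta(\hat\gamma)\leq\delta(w)+2\delta(\gamma/w)=2\delta(\gamma)-\delta(w).
\]
By independence $\delta(\gamma,\gamma_2/x')=\delta(\gamma/x')+\delta(\gamma_2/\gamma,x)=b(\ft)$, and in the same way $\delta(\gamma,\gamma_2/x_2')=b(\ft)$. Putting $c=\delta(\gamma/\hat\gamma)$, we deduce $b(\hat\ft)\geq2b(\ft)-2c$.

Lemma \ref{rddim}, applied to $\hat\gamma\gamma=\gamma_2$ and to its two components, gives
\[
\delta(\hat\gamma)+2c\leq2\delta(\gamma),\quad\delta(\hat g)+2\delta(g/\hat g)\leq2\delta(g),\quad\delta(\hat h)+2\delta(h/\hat h)\leq2\delta(h).
\]
Moreover $c\leq\delta(g/\hat g)+\delta(h/\hat h)$. Hence $\ex(\hat\ft)\geq2\ex(\ft)-8c+2c+6c=2\ex(\ft)$.
\end{proof}

\begin{prop}
\label{excess}
Every transition has $\ex(\ft)\leq0$.
\end{prop}
\begin{proof}
Suppose that some balanced transition has positive excess, and let $\theta$ be the supremum of $\ex(\ft)/\delta(\gamma)$ over such transitions. Since $\ex(\ft)\leq7\delta(\gamma)$, we have $0<\theta\leq7$. For such a $\ft$ the transition in Lemma \ref{doubling} is balanced, so
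\[
2\ex(\ft)\leq\theta\,\delta(\hat\gamma)\leq\theta(2\delta(\gamma)-\delta(w)).
\]
The same holds for the reversal of $\ft$, hence $\ov(\ft)\leq2(\delta(\gamma)-\ex(\ft)/\theta)$. Proposition \ref{balanced} now gives
\[
1\leq20\left(\frac{\delta(\gamma)}{\ex(\ft)}-\frac1\theta\right),
\]
which is false when $\ex(\ft)/\delta(\gamma)$ is close to $\theta$. This settles the balanced case, over every set of parameters.

Suppose now that a singular transition has positive excess. Iterating Lemma \ref{doubling}, we obtain singular transitions $(x,g,h)$ of arbitrarily large excess, whose ends satisfy $r(x)=r(x')=e^{-t}$ for one fixed $t$. Let $m=w_t(x)$ and $m'=w_t(x')$. Their norms as operators on $V$ depend only on $t$, so $\delta(m,m')$ is bounded in terms of $t$. The transition $(m^{-1}x,\,m'^{-1}gm,\,h)$ over $C\cup\{m,m'\}$ is balanced, and its excess is at least that of $(x,g,h)$ minus $8\delta(m,m')$. This is eventually positive, a contradiction.

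The case in which $x^{-1}$ is singular follows by inversion, and the remaining case is Proposition \ref{regular}.
\end{proof}

\subsection{From transitions to matrix coefficients}
\label{seccoef}

We return to the group $\Gamma$ itself and record the outcome of this section.

\begin{prop}
\label{coefficients}
For every $\eta>0$ there is $k_0$ with the following property. Let $k\geq k_0$ and $n\geq k_0k$. Let $F\in l^2(B_k\times B_k)$, $\alpha\in l^2(B_k)$ and $\psi,\psi'\in l^2(\Gamma\setminus B_n)$ be non-negative and of norm at most $1$. Then
\[
\sum_{g,h,x}F(g,h)^{1/4}\,\alpha(g)^{3/4}\alpha(h)^{3/4}\,\psi(x)\,\psi'(gxh^{-1})\leq e^{\eta k}.
\]
\end{prop}
\begin{proof}
Otherwise there is a sequence of counterexamples with $k_i\rightarrow\infty$ and $n_i/k_i\rightarrow\infty$. Form the ultraproduct, with $n$, $F$ and $\alpha$ in the language. Write $f(\gamma)=F(\gamma)^{1/4}\alpha(g)^{3/4}\alpha(h)^{3/4}$. Every point $(x,\gamma)$ of the definable set $\Omega=({}^*\Gamma\setminus B_n)\times B_k\times B_k$ is a transition $\ft$ without parameters.

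For $r$ rational, the set $\{F\geq e^{rk}\}$ has at most $e^{-2rk}$ elements. Hence $\st(k^{-1}\log F(\gamma))\leq-\delta(\gamma)/2$, and similarly for $\alpha$. By Proposition \ref{excess},
\[
\st(k^{-1}\log f(\gamma))+b(\ft)/2\leq\ex(\ft)/8\leq0.
\]
Using the counting functions, we see that $(x,\gamma)$ lies in a set $X\subset\Omega$, definable without parameters, of the following kind. There are rationals $r$, $r_1$, $r_2$ with $r+(r_1+r_2)/2<\eta/2$ such that $f\leq e^{rk}$ on $X$, and the maps $(x,\gamma)\mapsto x$ and $(x,\gamma)\mapsto\gamma\cdot x$ have fibers of size at most $e^{r_1k}$ and $e^{r_2k}$ in $X$.

There are countably many such sets, so by saturation finitely many of them cover $\Omega$. These finitely many statements hold for almost every index $i$. By the Cauchy--Schwarz inequality each of the sets contributes at most $e^{\eta k_i/2}$ to the sum, which is a contradiction for $k_i$ large.
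\end{proof}

\section{Statement of the result}
\label{s4}

We can now combine Proposition \ref{coefficients} with the projections constructed in subsection \ref{secamen}.

\begin{thm}
\label{result}
Let $K$ be a local field of characteristic zero and $\Gamma$ a cocompact lattice in $\SL(3,K)$. Then $L\Gamma$ is strongly solid if and only if $\Gamma$ has no subgroup isomorphic to $\zz\times\mathbb F_2$.
\end{thm}
\begin{proof}
The condition is clearly necessary. Suppose that it holds, and that the normalizer $\GG_0$ of a diffuse amenable subalgebra $A_0\subset L\Gamma$ generates a non-amenable algebra. Let $1_A\neq0$ be a central projection of $\GG_0''$ such that $\GG_0''1_A$ has no amenable summand. Put $A=A_01_A$ and $\GG=\GG_01_A$.

Let $\epsilon=1/200$ and $\rho=8^{-4}$, and let $\epsilon_0$ be given by Proposition \ref{folner}. By Lemma \ref{witness} there are a symmetric random $u\in\GG$ and contractions $y=y(u)$, supported on some ball $B_R$ with $R\geq1$, such that $y(u^*)=y(u)^*$, $\|\E\,y\otimes\bar y\|_{\min}\leq\rho$, and the element
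\[
c=\tfrac14\,\E\,E_A((y-u)^*(y-u))
\]
satisfies $\tau_A(c)\leq\epsilon_0$. Note that $0\leq c\leq1_A$.

Apply Proposition \ref{folner} with an arbitrarily large radius $n_0$, obtaining a projection $q$ of rank $d$. Let $n\geq n_0$ be the largest integer with $\Tr(qP_n)\leq\epsilon d$. By Lemma \ref{growth},
\[
\epsilon d<\Tr(qP_{n+1})\leq\sqrt d\,D(n+1).
\]
Put $j=2\lceil\sqrt n\rceil$. If $n_0$ is large, then $d\leq2^j$, and Proposition \ref{coefficients} applies with $k=Rj$ and $\eta=1/(2R)$.

Let $X_u$ be the operator $\xi\mapsto y\xi y^*$ on $l^2(\Gamma)$. On the Hilbert--Schmidt operators from $qL^2(A)$ to $l^2(\Gamma)$ consider the contraction
\[
\Theta(S)=\E\,X_uS\,(qU_u^*q),
\]
which is self-adjoint by symmetry. From $y\xi y^*-u\xi u^*=(y-u)\xi y^*+u\xi(y-u)^*$ we get
\[
\E\,\|(X_u-U_u)q\|_{\HS}^2\leq8\Tr(q(L_c+R_c))\leq8\epsilon d.
\]
Moreover $\E\Tr(qU_uqU_u^*)\geq(1-\epsilon/2)d$. The operator $S=(1-P_n)q$ satisfies $\|S-q\|_{\HS}^2\leq\epsilon d$, and therefore
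\[
\langle\Theta S,S\rangle\geq(1-\epsilon/2-\sqrt{8\epsilon}-2\sqrt\epsilon)\,d\geq d/2.
\]
Since $j$ is even and $\|S\|_{\HS}^2\leq d$, Jensen's inequality gives $\langle\Theta^jS,S\rangle\geq2^{-j}d$.

Expand this number in an orthonormal basis of $qL^2(A)$. It is a sum of $d^2$ terms of the form $\E\,\zeta\langle Y\psi Y^*,\psi'\rangle$. Here $Y$ is a product of $j$ independent copies of $y$, the random scalar $\zeta$ has modulus at most $1$, and $\psi$, $\psi'$ are images of basis vectors under $S$. In particular $\psi$ and $\psi'$ have norm at most $1$ and vanish on $B_n$. One of these terms has modulus at least $2^{-j}/d\geq4^{-j}$. Setting $F(g,h)=\E\,\zeta\,Y(g)\overline{Y(h)}$ for this term, we obtain
\begin{equation}
\label{final}
\sum_{g,h,x}|F(g,h)|\,|\psi(x)|\,|\psi'(gxh^{-1})|\geq4^{-j}.
\end{equation}

The function $\alpha(g)=(\E\,|Y(g)|^2)^{1/2}$ is supported on $B_{Rj}$, has norm at most $1$, and $|F(g,h)|\leq\alpha(g)\alpha(h)$. If $Y'$ is an independent copy of $Y$, then
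\[
\|F\|_2^2\leq\E\,|\langle Y,Y'\rangle|^2=\|(\E\,y\otimes\bar y)^j\|_2^2\leq\rho^{2j}.
\]
Writing $|F(g,h)|\leq\rho^{j/4}\,|\rho^{-j}F(g,h)|^{1/4}\alpha(g)^{3/4}\alpha(h)^{3/4}$ and applying Proposition \ref{coefficients}, we see that the left hand side of (\ref{final}) is at most $8^{-j}e^{j/2}$. As $e^{1/2}<2$, this is the desired contradiction.
\end{proof}

\begin{cor}
Let $\Gamma\subset\SL(3,\rr)$ be the group of elements of reduced norm one in an order of a central division algebra of degree $3$ over $\mathbb Q$. Then $L\Gamma$ is a strongly solid $\mathrm{II}_1$ factor. In particular, every non-amenable subfactor of $L\Gamma$ is prime and has no Cartan subalgebra.
\end{cor}
\begin{proof}
The algebra splits over $\rr$, and it is classical that $\Gamma$ is a cocompact lattice. A non-trivial element of $\Gamma$ generates a maximal subfield, so its centralizer is abelian. Hence $\Gamma$ has infinite conjugacy classes and does not contain $\zz\times\mathbb F_2$, and Theorem \ref{result} applies. The last assertion is a formal consequence of strong solidity (\cite{OP}).
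\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} J. Bassi and F. R\u{a}dulescu, \textit{A mixing property for the action of $\SL(3,\zz)\times\SL(3,\zz)$ on the Stone-\v{C}ech boundary of $\SL(3,\zz)$}, arXiv preprint (2021).

\bibitem{BB} M. Bays and E. Breuillard, \textit{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 627--681.

\bibitem{BC} R. Boutonnet and A. Carderi, \textit{Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups}, Geom. Funct. Anal. 25 (2015), 1688--1705.

\bibitem{BIP} R. Boutonnet, A. Ioana and J. Peterson, \textit{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 445--482.

\bibitem{BO} N. P. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CS} I. Chifan and T. Sinclair, \textit{On the structural theory of $\mathrm{II}_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 1--33.

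\bibitem{Co} A. Connes, \textit{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \textit{On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \textit{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005), 243--268.

\bibitem{Hr} E. Hrushovski, \textit{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013), 463--495.

\bibitem{Jo} P. Jolissaint, \textit{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem{KT} L. Kramer and K. Tent, \textit{Asymptotic cones and ultrapowers of Lie groups}, Bull. Symbolic Logic 10 (2004), 175--185.

\bibitem{La} V. Lafforgue, \textit{A proof of property (RD) for cocompact lattices of $\SL(3,\rr)$ and $\SL(3,\cc)$}, J. Lie Theory 10 (2000), 255--267.

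\bibitem{LS} V. Lafforgue and M. de la Salle, \textit{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011), 71--116.

\bibitem{Ma} G. A. Margulis, \textit{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{OA} OpenAI, \textit{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.

\bibitem{Oz1} N. Ozawa, \textit{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem{Oz2} N. Ozawa, \textit{Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012), 333--344.

\bibitem{OP} N. Ozawa and S. Popa, \textit{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010), 713--749.

\bibitem{Pi} G. Pisier, \textit{Random matrices and subexponential operator spaces}, Israel J. Math. 203 (2014), 223--273.

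\bibitem{PV} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014), 215--239.

\bibitem{RRS} J. Ramagge, G. Robertson and T. Steger, \textit{A Haagerup inequality for $\widetilde A_1\times\widetilde A_1$ and $\widetilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998), 702--731.

\end{thebibliography}

\end{document}
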